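# Universal persistence of integrated random walks, and Burgers turbulence with stable initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be any random walk or Lévy process attracted to a strictly $\alpha$-stable law with positivity parameter $\rho\in(0,1)$. We prove that the probability that the integral of $S$ stays positive up to time $t$ is regularly varying with index $-(1-\rho)/(1+\alpha\rho)$. This settles, in a sharp form, the universality conjecture for the Profeta–Simon exponent. We also construct the harmonic function, prove a conditional invariance principle, and treat iterated integrals of every order. For centred walks we obtain the asymptotics $Cn^{-1/4}$ assuming only finite variance. Finally, we compute the Hausdorff dimension of the Lagrangian regular points of the inviscid Burgers equation with stable initial velocity, and find a phase in which the shocks are discrete.

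## 1. Introduction

Let $L$ be a strictly $\alpha$-stable Lévy process, $0<\alpha\le2$, with $\rho=P(L_1>0)\in(0,1)$. Profeta and Simon [PS2] studied the windings of the Kolmogorov process $(\int L,L)$. The basic quantity is the first half-winding time, at which $\int L$ first vanishes. In [PS1, Theorem A] they proved that, from a positive starting position, its tail is $\asymp t^{-\theta}$, where

$$\theta=\frac{1-\rho}{1+\alpha\rho}.\tag{1.1}$$

Two problems motivate this line of work; see the survey [AS]. Is the exponent universal? And what is the dimension of the set of particles that avoid all shocks in Burgers turbulence with stable data? We solve both.

### Universality

Let $\mathbb T=\{0,1,2,\dots\}$ or $[0,\infty)$. Let $(S_t)_{t\in\mathbb T}$ be, accordingly, a random walk or a Lévy process with $S_0=0$. Our only assumption is that, for some positive function $a$,

$$S_t/a(t)\Rightarrow L_1\qquad(t\to\infty).\tag{H}$$

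Fix $m\ge2$. Under $P_z$, for $z\in\mathbb R^m$, define the Markov process $Z=(Z^1,\dots,Z^m)$ by

$$Z^1_t=z_1+S_t,\qquad Z^j_t=z_j+\int_{(0,t]}Z^{j-1}_s\,ds,$$

where $ds$ is counting measure in discrete time. Put

$$\tau=\inf\{t\in\mathbb T,\ t>0:Z^m_t\le0\},\qquad p_t(z)=P_z(\tau>t),\qquad D=\{z:z_m>0\}.$$

In continuous time we set $\tau=0$ for $z\notin D$. In discrete time, non-integer times are rounded down. Let $D_*$ be the set of $z$ such that $p_t(z)>0$ for all $t$. It contains the open positive orthant and, in discrete time, the origin. For a walk and $m=2$,

$$p_n(0)=P(A_1>0,\dots,A_n>0),\qquad A_n=S_1+\dots+S_n.$$

The best previous results are as follows; the first four concern $m=2$.

* Sinai [S1] proved $p_n\asymp n^{-1/4}$ for the simple walk. Dembo, Ding and Gao [DDG] extended this to all centred walks with finite variance.
* Assuming $2+\delta$ moments, Denisov and Wachtel [DW] proved $p_n(z)\sim V(z)n^{-1/4}$. Under the same assumption, Bär, Duraj and Wachtel [BDW] proved conditional invariance principles.
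* For $1<\alpha<2$, the order [DDG] and the exact asymptotics [V] were known for certain walks whose limit has no positive jumps.
* For $S=L$, the order $t^{-\theta}$ is the result of [PS1].
* For higher integrals, Aurzada and Dereich [AD] proved universality up to logarithmic factors, assuming exponential moments.

The problem under (H) is raised in [AS]. It is recorded as open, for both walks and Lévy processes, in [BBT].

**Theorem 1.** *There is $\theta_m\in(0,1-\rho]$, depending only on $(\alpha,\rho,m)$, with*
$$\theta_2=\frac{1-\rho}{1+\alpha\rho},$$
*such that the following holds under* (H).

1. *There are a slowly varying function $\ell$ and a function $V:D_*\to(0,\infty)$ such that*
$$p_t(z)\sim V(z)\,t^{-\theta_m}\ell(t)\qquad(t\to\infty,\ z\in D_*).$$
*If $S=L$, one can take $\ell\equiv1$.*
2. *Extended by zero, $V$ satisfies $E_z[V(Z_t);\tau>t]=V(z)$.*
3. *Under $P_z(\cdot\mid\tau>t)$, $z\in D_*$, the process $(S_{tu}/a(t))_{0\le u\le1}$ converges in Skorokhod space to a law depending only on $L$ and $m$.*

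Already for the walk itself ($m=1$), a slowly varying factor cannot be avoided under (H). The next theorem identifies $\ell$ in two main cases. It removes the extra moments from the tail asymptotics of [DW], and the structural assumptions on the step law from those of [V].

**Theorem 2.** *Let $m=2$, and let $S$ be a walk with step $\xi$ satisfying* (H) *with $\alpha>1$. Suppose that either* (a) *$E\xi^2<\infty$, or* (b) *$E(\xi^+)^{\alpha+\delta}<\infty$ for some $\delta>0$. Then, for some $C\in(0,\infty)$,*
$$p_n(0)\sim C\sqrt{a(n)/n}.$$
*In particular, $p_n(0)\sim Cn^{-1/4}$ for every non-degenerate centred walk with finite variance.*

The exponent in [PS2, Theorem B] is universal too. For a walk, let $T_1$ be the first $n\ge1$ with $A_n\le0$, let $T_2$ be the next time with $A_n>0$, and continue alternately. Put $\bar\theta=\rho/(1+\alpha(1-\rho))$.

**Corollary 3.** *Under* (H), *$P(T_k>n)=n^{-\min(\theta,\bar\theta)+o(1)}$ for every $k\ge2$.*

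### Burgers turbulence

Let $1<\alpha\le2$, and extend $L$ to $\mathbb R$ with stationary independent increments. Consider $\partial_tu+u\,\partial_xu=0$ with $u(\cdot,0)=L$. The entropy solution at time $t>0$ is determined by the convex minorant of

$$F(x)=\int_0^xL_y\,dy+\frac{x^2}{2t}.$$

Let $\mathcal C$ be the set where $F$ equals its convex minorant. Up to a countable set, this is the set of *Lagrangian regular points*: the initial positions of the particles not yet absorbed in a shock.

Sinai [S2] found $\dim_H\mathcal C=1/2$ for Brownian data. Bertoin [B2] found $1/\alpha$ when $L$ has no positive jumps. Janicki and Woyczynski [JW] conjectured the value $1/\alpha$ in general. Simon [Si] disproved this for $\alpha$ close to $1$, without determining the dimension.

**Theorem 4.** *For each $t>0$, almost surely,*
$$\dim_H\mathcal C=\max(0,1-2\theta)=\max\Big(0,\ \frac{(\alpha+2)\rho-1}{1+\alpha\rho}\Big).$$
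*If $\rho<1/(\alpha+2)$, then $\mathcal C$ is almost surely locally finite, so there are only finitely many shocks in each bounded interval.*

The dimension is therefore less than $1/\alpha$ whenever $L$ has positive jumps. It equals $\alpha/(\alpha+2)$ for symmetric data. For data with no negative jumps it equals $1-2/\alpha^2$ when $\alpha\ge\sqrt2$, and the shocks are discrete when $\alpha<\sqrt2$.

### Method

The proofs in [AD, DW, BDW] couple $S$ with its limit at a quantitative rate, and (H) provides no rate. We use compactness instead. Monotonicity gives an a priori bound on the decay of $p_t$ with an exponent less than $1$. This is what makes the conditioned process tight in spite of heavy tails. Its limit points are then identified by an ergodic theorem for the killed stable process.

The use of correlation inequalities in persistence problems goes back at least to [AD]. The identity in Section 6 is a variant of decompositions in [DDG] and [M]. The covering argument in Section 7 is Sinai's idea [S2]. The value (1.1) is taken from [PS1]; we do not compute $\theta_m$ for $m\ge3$.

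## 2. Preliminaries

Products, quotients and inequalities of vectors are coordinatewise, and $|\cdot|$ is the maximum norm. Write

$$\mathbf 1=(1,\dots,1),\qquad e(t)=(a(t),\,ta(t),\dots,\,t^{m-1}a(t)),\qquad M_t=\sup_{u\le t}|S_u|.$$

Hats denote the objects for $S=L$ and $a(t)=t^{1/\alpha}$. By scaling, if $\hat Z$ starts from $y\hat e(\lambda)$, then $(\hat Z_{\lambda u}/\hat e(\lambda))_u$ is a copy of $\hat Z$ started from $y$.

We use four classical facts.

* **Regular variation.** Under (H), $a$ is regularly varying with index $1/\alpha$ and may be taken increasing. Moreover $S_{t\cdot}/a(t)\Rightarrow L$ in Skorokhod space. For each $\eta>0$, Potter's bounds give
$$C^{-1}(t/s)^{1/\alpha-\eta}\le a(t)/a(s)\le C(t/s)^{1/\alpha+\eta}\qquad(1\le s\le t).$$
* **Harris's inequality.** Increasing functions of independent variables are positively correlated. The process $Z$ is increasing in $z$ and in the increments of $S$. So events given by lower bounds on values or infima of $S$ and $Z$ are positively correlated. In continuous time this follows by discretization, since association is preserved by limits in law.
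* **Bingham's estimate** [B1, Proposition VIII.2]. For $\lambda\ge1$, $P(\inf_{[0,\lambda]}L>-1)\ge c\lambda^{\rho-1}$.
* **Doob's theorem** (see [KS]). Suppose a Markov kernel has an invariant probability and its transition probabilities are mutually equivalent. Then its iterates converge to that probability in total variation, from every starting point.

**Lemma 5.** *Let $s>0$.*

(a) *Under $P_y$, $\hat Z_s$ is a linear function of $y$ plus a random vector that has a bounded density and does not depend on $y$.*

(b) *Every uniform neighbourhood of a continuous function $g$ on $[0,s]$ with $g(0)=0$ has positive probability for $L$. Consequently $\hat Z_s$ has full support, and $P_y(\hat\tau>s,\hat Z_s\in O)>0$ for all $y\in D$ and all nonempty open $O\subset D$.*

(c) *The measures $P_y(\hat\tau>s,\hat Z_s\in\cdot)$, $y\in D$, are mutually equivalent.*

*Proof.* (a) The characteristic function of the random part has modulus
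$$\exp\Big(-c\int_0^s\Big|\sum_j\zeta_j\frac{u^{j-1}}{(j-1)!}\Big|^\alpha du\Big)\le e^{-c_s|\zeta|^\alpha},$$
which is integrable.

(b) The first assertion is classical for $\alpha=2$. For $\alpha<2$, approximation and concatenation reduce it to $g(u)=vu$. Decompose $L$ into the compensated jumps smaller than $\eta$, an independent compound Poisson process, and a drift $d_\eta u$. The first part tends uniformly to zero in probability as $\eta\to0$.

The second part follows $(v-d_\eta)u$ within $4\eta$ with positive probability, provided jumps of the required sign exist. If $L$ has jumps of only one sign, then $\alpha>1$, and $d_\eta$ tends to infinity with the opposite sign. So the proviso holds for small $\eta$ in every case.

Full support follows. For the last assertion, choose a smooth $\varphi>0$ such that $(\varphi^{(m-1)},\dots,\varphi)$ equals $y$ at time $0$ and lies in $O$ at time $s$. Then take $g=\varphi^{(m-1)}-y_1$.

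(c) For a Borel set $B$, put $u_s(y)=P_y(\hat\tau>s,\hat Z_s\in B)$. By (a), the function $y\mapsto E_yu_{s-\delta}(\hat Z_\delta)$ is continuous. It differs from $u_s$ by at most $P_y(\hat\tau\le\delta)$, which tends to zero locally uniformly in $D$ as $\delta\to0$. So $u_s$ is continuous on $D$.

If $u_s$ is positive somewhere, then so is $u_{s/2}$, and hence $u_{s/2}$ is positive on an open set. By (b), $u_s>0$ throughout $D$. ∎

**Lemma 6.** *Let $t_n\to\infty$ and $s_n/t_n\to s>0$. Start $Z$ from $Y_ne(t_n)$, where $Y_n$ is independent of $S$ and $Y_n\Rightarrow Y$. Then $Z_{t_n\cdot}/e(t_n)$ converges in law to $\hat Z$ started from $Y$. If $Y\in D$ has a density, then $1_{\{\tau>s_n\}}$ converges jointly to $1_{\{\hat\tau>s\}}$.*

*Proof.* The first claim follows from the functional limit theorem by integration; the coordinates $j\ge2$ converge locally uniformly. Shifting $Y_m$ shifts $\min_{[0,s]}\hat Z^m$ by the same amount. So if $Y$ has a density, this minimum is almost surely nonzero, which gives the second claim. ∎

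## 3. A priori estimates

Since $\rho>0$, we can fix numbers $\beta,b,r$ with

$$1-\rho<\beta<1,\qquad \alpha\beta<b<r<\alpha.$$

**Lemma 7.** *There are $c>0$ and $t_0$ such that, for $s,t\in\mathbb T$ with $t_0\le s\le t$,*
$$P_{e(s)}(\tau>t,\ Z_t\ge e(t))\ge c\,(s/t)^\beta.$$

*Proof.* By Bingham's estimate,
$$P\big(\inf\nolimits_{[1,\lambda]}L>0\big)\ge P(L_1>1)\,P\big(\inf\nolimits_{[0,\lambda]}L>-1\big)>\lambda^{-\beta}$$
for some large integer $\lambda$. Hence $P(\inf_{[u,\lambda u]}S>0)\ge\lambda^{-\beta}$ for all large $u$. By Lemmas 5(b) and 6, the probabilities $P(\inf_{[0,s]}S>-a(s))$ and $P_0(Z_t\ge e(t))$ are bounded below for large $s$ and $t$.

Cover $[s,t]$ by at most $1+\log_\lambda(t/s)$ intervals $[\lambda^ks,\lambda^{k+1}s]$. On the intersection of the corresponding events, the process started from $e(s)$ has $Z^1>0$ on $[0,t]$. Therefore it survives, and it also satisfies $Z_t\ge e(t)$. Harris's inequality gives the claim. ∎

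By the Markov property and monotonicity, for $t_0\le s\le t$ and every $u$,
$$p_u(e(s))\ge p_{t+u}(e(s))\ge c(s/t)^\beta p_u(e(t)).$$
By Potter's bounds, $ye(s)\le e(ks)$ for some integer $k\le C(1+|y|)^{b/\beta}$. Hence

$$p_u(ye(s))\le C(1+|y|)^b\,p_u(e(s))\qquad(s\ge t_0,\ u\in\mathbb T,\ y\in\mathbb R^m).\tag{3.1}$$

Now fix $z\in D_*$. For large $s$, Harris's inequality gives $P_z(\tau>s,Z_s\ge e(s))\ge c\,p_s(z)$. Thus

$$p_{s+u}(z)\ge c\,p_s(z)\,p_u(e(s))\qquad(s\ge s_z,\ u\in\mathbb T).\tag{3.2}$$

Combining this with Lemma 7, and adjusting the constant for small $s$, we get

$$p_s(z)\le C_z(t/s)^\beta p_t(z)\qquad(1\le s\le t).\tag{3.3}$$

Let $\mu_t^z$ be the law of $Z_t/e(t)$ under $P_z(\cdot\mid\tau>t)$.

**Lemma 8.** *For $z\in D_*$,*
$$\sup_{t\ge1}E_z\big[(M_t/a(t))^r\mid\tau>t\big]<\infty.$$
*Consequently the laws $\mu_t^z$ have bounded $r$-th moments. Their limit points as $t\to\infty$ are carried by $D$ and have densities bounded by a common constant.*

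*Proof.* We first bound the moments without conditioning. Choose $c_0$ with $P(M_t\le c_0a(t))\ge1/2$ for all $t\ge1$. Splitting $[0,kt]$ into $k$ blocks gives $1/2\le P(M_t\le2c_0a(kt))^k$. Thus

$$P(M_t>2c_0a(kt))\le1/k.\tag{3.4}$$

Since $r<\alpha$, Potter's bounds give $EM_t^r\le Ca(t)^r$.

Let $\Delta_j=\sup_{2^j\le u\le2^{j+1}}|S_u-S_{2^j}|$, so that $M_t\le M_1+\sum_{1\le2^j\le t}\Delta_j$. The variable $\Delta_j$ is independent of $\{\tau>2^j\}$. By (3.3) and $r/\alpha>\beta$, there is $\eta>0$ such that
$$E_z[\Delta_j^r\mid\tau>t]\le Ca(2^j)^r\,\frac{p_{2^j}(z)}{p_t(z)}\le Ca(t)^r(2^j/t)^\eta.$$
Also $E_z[M_1^r\mid\tau>t]\le Ct^\beta\le Ca(t)^r$. Sum these bounds, using Minkowski's inequality if $r\ge1$ and subadditivity of $x^r$ otherwise. This proves the first assertion. The moment bound on $\mu^z_t$ follows from $|Z_t/e(t)|\le C(|z|+M_t)/a(t)$.

Finally, by (3.3), $\mu_t^z$ is at most a constant times the law of $Z_t/e(t)$ given $\tau>t/2$. By tightness of $\mu^z_{t/2}$ and Lemma 6, each limit point of this last law is the law of $\hat Z_1/\hat e(2)$ from a random starting point. Lemma 5(a) bounds its density. In particular, limit points of $\mu_t^z$ do not charge $\partial D$. ∎

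## 4. An ergodic theorem for the killed stable process

For $\lambda\ge1$, define a kernel on $D$ by

$$K_\lambda f(y)=E_y\big[f(\hat Z_{\lambda-1}/\hat e(\lambda));\ \hat\tau>\lambda-1\big].$$

Scaling gives $K_\lambda K_\kappa=K_{\lambda\kappa}$.

**Proposition 9.** *There exist $\theta_m\in(0,1-\rho]$, a function $h>0$ on $D$, and a probability $\nu$ on $D$ with the following properties. The measure $\nu$ has a bounded density and a finite $r$-th moment, charges every nonempty open subset of $D$, and satisfies $\nu K_\lambda=\lambda^{-\theta_m}\nu$. For bounded measurable $f$ and $y\in D$,*

$$\lambda^{\theta_m}K_\lambda1(y)\le C(1+|y|)^b,\qquad \lim_{\lambda\to\infty}\lambda^{\theta_m}K_\lambda f(y)=h(y)\nu(f).\tag{4.1}$$

*Proof.* Section 3 applies to $S=L$, and in this case $D_*=D$ by Lemma 5(b).

*Step 1: the exponent.* Put $q(\lambda)=K_\lambda1(\mathbf 1)$. By scaling, (3.1) gives
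$$K_\kappa1(y)\le C(1+|y|)^bq(\kappa).$$
With Lemma 8, this yields $q(\lambda\kappa)\le Cq(\lambda)q(\kappa)$ for $\lambda,\kappa\ge2$. In the other direction, Harris's inequality gives
$$q(\lambda\kappa)\ge P_{\mathbf 1}\big(\hat\tau>\lambda-1,\ \hat Z_{\lambda-1}\ge\hat e(\lambda)\big)\,q(\kappa)\ge P_0(\hat Z_1\ge\hat e(2))\,q(\lambda)q(\kappa).$$
Since $q$ is monotone, Fekete's lemma, applied in both directions, gives $q(\lambda)\asymp\lambda^{-\theta_m}$ for some $\theta_m\ge0$. This proves the bound in (4.1). By (3.3), $\theta_m\le\beta$ for every admissible $\beta$, so $\theta_m\le1-\rho$.

The event $\{\liminf_{t\to\infty}t^{-(m-1+1/\alpha)}\hat Z^m_t<0\}$ is a tail event for the increments of $L$. Its probability is at least $P_0(\hat Z^m_1<-1)>0$, so it is almost sure. Hence $q(\lambda)\to0$ and $\theta_m>0$.

*Step 2: an invariant measure.* Consider the semigroup $R_t=e^{\theta_mt}K_{e^t}$. For fixed $y$ and $t\ge1$, the measures $R_t(y,\cdot)$ have bounded masses by Step 1, and bounded $r$-th moments by Lemma 8. They also have bounded densities, because $R_t=R_{t-1}R_1$ and Lemma 5(a) applies to $R_1$. For $y=\mathbf 1$ the masses are bounded below.

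By the Dunford–Pettis theorem, the averages $T^{-1}\int_1^TR_t(\mathbf 1,\cdot)\,dt$ converge weakly in $L^1$ along some sequence $T\to\infty$. The limit is nonzero and invariant under every $R_s$. Let $\nu$ be its normalization.

For fixed $s>0$, the measures $R_s(y,\cdot)$ are mutually equivalent by Lemma 5(c). Since $\nu=\nu R_s$, they are all equivalent to $\nu$. In particular $\nu$ charges open sets.

*Step 3: an invariant function.* Let $g=\limsup_{t\to\infty}R_t1$. By Step 1, monotonicity and Lemma 5(b),
$$0<c\,R_1(y,\{x:x\ge\mathbf 1\})\le g(y)\le C(1+|y|)^b.$$
The reverse Fatou lemma gives $g\le R_sg$. Both sides have the same finite $\nu$-integral, so they agree $\nu$-almost everywhere. Put $h=R_1g>0$. Since $R_1(y,\cdot)\ll\nu$, we have $R_sh=R_1R_sg=h$ everywhere. Normalize $h$ so that $\nu(h)=1$.

*Step 4: convergence.* The Markov semigroup $f\mapsto R_t(hf)/h$ has invariant probability $h\nu$ and mutually equivalent transition probabilities. By Doob's theorem it converges in total variation along integer times. It then converges along all times, since the distance to equilibrium is nonincreasing. Thus, for bounded $f$ and $\varepsilon>0$,
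$$R_t(f1_{\{h>\varepsilon\}})(y)\to h(y)\,\nu(f1_{\{h>\varepsilon\}}).$$
The moment and density bounds of Step 2 show that $\sup_{t\ge1}R_t(y,\{h\le\varepsilon\})\to0$ as $\varepsilon\to0$. This proves (4.1). ∎

Taking $f=1$ gives $\hat p_t(y)\sim h(y)t^{-\theta_m}$. Comparison with [PS1, Theorem A] shows that $\theta_2=\theta$. Since $(\alpha,\rho)$ determines $L$ up to scale, $\theta_m$ depends only on $(\alpha,\rho,m)$.

## 5. Proofs of Theorem 1 and Corollary 3

Fix $z\in D_*$, and write $\mu_t=\mu_t^z$.

**Step 1: $\mu_t\Rightarrow\nu$.** Let $\mathcal M$ be the set of limit points of $\mu_t$ as $t\to\infty$. By Lemma 8, its members have uniformly bounded densities and $r$-th moments. Since $h>0$, it follows that $\inf_{\mu'\in\mathcal M}\mu'(h)>0$. Since $b<r$, dominated convergence in (4.1) also gives

$$\sup_{\mu'\in\mathcal M}\big|\lambda^{\theta_m}\mu'K_\lambda f-\mu'(h)\nu(f)\big|\to0\qquad(\lambda\to\infty)\tag{5.1}$$

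for every bounded $f$.

Suppose $\mu_{t_n}\Rightarrow\mu$, and fix $\lambda>1$. Along a subsequence, $\mu_{t_n/\lambda}\Rightarrow\mu'\in\mathcal M$. The Markov property at $t_n/\lambda$ and Lemma 6 give, for bounded continuous $f$,

$$\frac{p_{t_n}(z)}{p_{t_n/\lambda}(z)}\,\mu_{t_n}(f)\longrightarrow\mu'K_\lambda f.\tag{5.2}$$

So for every $\lambda$ there is $\mu'\in\mathcal M$ with $\mu(f)=\mu'K_\lambda f/\mu'K_\lambda1$. Letting $\lambda\to\infty$ and using (5.1), we find $\mu=\nu$.

**Step 2: regular variation.** Now (5.2) holds along every sequence, with $\mu'=\nu$. For $f=1$ it reads
$$p_t(z)/p_{t/\lambda}(z)\to\lambda^{-\theta_m}.$$

**Step 3: dependence on the starting point.** For $t\ge s\ge t_0$, let
$$f_{s,t}(y)=\frac{p_{t-s}(ye(s))}{p_{t-s}(e(s))}.$$
These functions are nondecreasing in $y$, and they are at least $1$ on $\{y\ge\mathbf 1\}$. By (3.1) they are bounded by $C(1+|y|)^b$. We claim that

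$$\sup_{t\ge s}|\mu_s^z(f_{s,t})-\nu(f_{s,t})|\to0\qquad(s\to\infty).\tag{5.3}$$

Couple $Y_s\sim\mu_s^z$ and $Y\sim\nu$ so that $Y_s\to Y$ in probability. Write $f=f_{s,t}$ and $B=\{|Y|\le R,\ |Y_s-Y|\le\varepsilon\}$, with $\varepsilon<1$. Monotonicity and the bounded density of $\nu$ give
$$E[|f(Y_s)-f(Y)|;B]\le C\int_{[-R,R]^m}\big(f(y+\varepsilon\mathbf 1)-f(y-\varepsilon\mathbf 1)\big)\,dy\le C_R\,\varepsilon.$$
The last inequality holds because the two translated cubes differ by a set of volume $O_R(\varepsilon)$. By Hölder's inequality, the complement of $B$ contributes at most $CP(B^c)^{1-b/r}$. Let $s\to\infty$, then $\varepsilon\to0$, then $R\to\infty$. This proves (5.3).

For $z,z'\in D_*$, the Markov property gives
$$\frac{p_t(z)}{p_t(z')}=\frac{p_s(z)}{p_s(z')}\cdot\frac{\mu^z_s(f_{s,t})}{\mu^{z'}_s(f_{s,t})}.$$
We have $\nu(f_{s,t})\ge\nu\{y\ge\mathbf 1\}>0$. So by (5.3) the last factor tends to $1$ as $s\to\infty$, uniformly in $t\ge s$. Thus $\log(p_t(z)/p_t(z'))$ satisfies Cauchy's criterion.

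Take $z_0=e(t_0)$, and define
$$V(z)=\lim_{t\to\infty}\frac{p_t(z)}{p_t(z_0)},\qquad \ell(t)=t^{\theta_m}p_t(z_0).$$
This proves part 1. The case $S=L$ was noted after Proposition 9.

**Step 4: harmonicity.** Divide the identity $p_{t+u}(z)=E_z[p_u(Z_t);\tau>t]$ by $p_u(z_0)$, and let $u\to\infty$. Dominated convergence applies by (3.1). This proves part 2.

**Step 5: the invariance principle.** Replace the rescaled path by zero on $[0,\varepsilon)$. By the Markov property at $\varepsilon t$, Step 1 and Lemma 6, the modified conditioned path converges in law. On $[\varepsilon,1]$, the limit is the first coordinate of $\hat Z$, started at time $\varepsilon$ from $Y\hat e(\varepsilon)$ with $Y\sim\nu$, and conditioned to survive.

The modification has uniform norm at most $M_{\varepsilon t}/a(t)$. By Lemma 8,
$$\limsup_{t\to\infty}E_z\big[(M_{\varepsilon t}/a(t))^r\mid\tau>t\big]\le C\lim_{t\to\infty}\frac{a(\varepsilon t)^r\,p_{\varepsilon t}(z)}{a(t)^r\,p_t(z)}=C\varepsilon^{r/\alpha-\theta_m},$$
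which tends to zero with $\varepsilon$. The unmodified laws are therefore Cauchy in the Prokhorov metric. Their limit is the limit as $\varepsilon\to0$ of the laws just described, so it depends only on $L$ and $m$. ∎

**Proof of Corollary 3.** Put $\theta_*=\min(\theta,\bar\theta)$. If $A_1,\dots,A_n$ are all positive or all negative, then $T_2>n$. So Theorem 1 for $S$ and $-S$ gives the lower bound.

For the upper bound, suppose that $P(T_k>s)\le C_\gamma s^{-\gamma}$ for every $\gamma\in(0,\theta_*)$. This holds for $k=1$. With $\Delta_j$ as in Lemma 8,
$$M_{T_k\wedge s}\le M_1+\sum_{1\le2^j\le s}\Delta_j1_{\{T_k>2^j\}}.$$
Since $\gamma<r/\alpha$, this gives $EM_{T_k\wedge s}^r\le Ca(s)^rs^{-\gamma}$.

Let $\sigma$ be the least integer $s\ge1$ with $T_k\le s$ and $M_{T_k}<a(s)$. Then $P(\sigma>s)\le Cs^{-\gamma}$, and $-e(\sigma)<Z_{T_k}<e(\sigma)$. For both $S$ and $-S$, (3.2) and Theorem 1 give $p_n(e(s))\le C(s/n)^{\gamma'}$ for $0<\gamma'<\gamma$. By the strong Markov property,
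$$P(T_{k+1}-T_k>n)\le C\,E[\sigma^{\gamma'}]\,n^{-\gamma'}.$$
This completes the induction. ∎

## 6. Proof of Theorem 2

In both cases $L$ has no positive jumps, so $\rho=1/\alpha$ and $\theta=(\alpha-1)/(2\alpha)$. Write $p_n=p_n(0)$, and normalize $V$ by $V(0)=1$.

For $x>0$, apply (3.2) with $z=0$ and the least admissible $s$ such that $a(s)\ge x$. This gives

$$\frac{p_n(x,x)}{p_n}\le\frac C{p_s}\le C(1+x)^\gamma\qquad(n\ge0).\tag{6.1}$$

In case (a) we can take $\gamma=1/2$, because $p_s\asymp s^{-1/4}$ by [DDG]. In case (b) we can take $\gamma=(\alpha-1+\delta)/2$, by Theorem 1. In both cases $E(\xi^+)^{1+2\gamma}<\infty$.

Consider the convex minorant of $(A_k)_{0\le k\le n}$, where $A_0=0$. Its final slope minus its initial slope is
$$G_n=\max_{0\le i<n}\frac{A_n-A_i}{n-i}-\min_{0<j\le n}\frac{A_j}j.$$
We compute $EG_n$ in two ways.

First, $G_n$ is built from averages of $S$ over initial and final intervals. This functional is Skorokhod-continuous at paths that are continuous at both endpoints. So $G_n/a(n)$ converges in law to the corresponding functional $\hat G\ge0$ of $L$. Since $G_n\le2M_n$ and we may take $r>1$, the convergence also holds in mean. By Lemma 5(b), $E\hat G>0$. Thus

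$$EG_n\sim a(n)\,E\hat G.\tag{6.2}$$

Second, $G_n=\sum_{k=1}^{n-1}J_k$, where the increase in slope at $k$ is
$$J_k=\Big(\min_{k<j\le n}\frac{A_j-A_k}{j-k}-\max_{0\le i<k}\frac{A_k-A_i}{k-i}\Big)^+.$$
Let $U_l=\max_{1\le j\le l}(-A_{j-1}/j)\ge0$. The minimum above equals $S_{k+1}-U'$, where $U'$ is the copy of $U_{n-k}$ built from the steps $\xi_{k+2},\xi_{k+3},\dots$. The maximum equals $S_k+U''$, where $U''$ is the copy of $U_k$ built from $\xi_k,\xi_{k-1},\dots$. Hence
$$J_k=(\xi_{k+1}-U'-U'')^+,$$
with three independent terms.

For $x>0$ we have $P(U_l<x)=p_{l-1}(x,x)$. Also, $J_k$ is the length of $\{x:U'<x<\xi_{k+1}-U''\}$. Therefore
$$EJ_k=E\int_0^{\xi^+}p_{n-k-1}(x,x)\,p_{k-1}(\xi-x,\xi-x)\,dx.$$
By (6.1), the ratio $EJ_k/(p_{n-k-1}p_{k-1})$ is bounded. By Theorem 1 and dominated convergence, as $k\to\infty$ and $n-k\to\infty$ it tends to
$$\kappa=E\int_0^{\xi^+}V(x,x)\,V(\xi-x,\xi-x)\,dx\in(0,\infty).$$
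Since $p_n$ is regularly varying with index $-\theta>-1$, summation gives
$$EG_n\sim\kappa\,\mathrm B(1-\theta,1-\theta)\,np_n^2,$$
where $\mathrm B$ is the Beta function. Comparison with (6.2) proves the theorem, with
$$C^2=\frac{E\hat G}{\kappa\,\mathrm B(1-\theta,1-\theta)}.\qquad∎$$

## 7. Proof of Theorem 4

Take $m=2$. By scaling we may assume $t=1$. For $x\in\mathbb R$ and $s\ge0$, put
$$X_x^\pm(s)=\pm\int_0^s(L_{x\pm u}-L_x)\,du.$$
For fixed $x$, these are two independent copies of $\int_0^sL$. With $F'(x)=L_x+x$,

$$F(x\pm s)-F(x)\mp sF'(x)=X_x^\pm(s)+s^2/2.\tag{7.1}$$

A point belongs to $\mathcal C$ exactly when $F$ has a global supporting line there. Proposition 9 and scaling give

$$\hat p_u(\hat e(\varepsilon))\asymp\min\{1,(\varepsilon/u)^\theta\}\qquad(u,\varepsilon>0).\tag{7.2}$$

### The parabola does not change the exponent

Let $\tilde Z$ and $\tilde\tau$ correspond to the process $L_s+s$.

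**Lemma 10.** *For $0<\eta<\theta$ and all $\varepsilon>0$, we have $P_{\hat e(\varepsilon)}(\tilde\tau>1)\le C_\eta\,\varepsilon^{\theta-\eta}$.*

*Proof.* Let $N(y)=\inf\{k>0:y\le\hat e(k)\}$. We first show that

$$E_y\big[(u\vee N(\hat Z_u))^\theta;\ \hat\tau>u\big]\le CN(y)^\theta\qquad(y\in D,\ u>0).\tag{7.3}$$

By monotonicity and scaling it suffices to take $y=\mathbf 1$. For $u\le1$, use $N(\hat Z_u)\le C(1+M_1)^\alpha$ and $\alpha\theta<r$. For $u\ge1$, use $N(\hat Z_u)\le u(1+|\hat Z_u/\hat e(u)|)^\alpha$, together with Lemma 8 and (7.2).

Fix $\lambda\ge2$ and put $c_\lambda=\lambda^{-\alpha/(\alpha-1)}$. We may assume $\varepsilon\le c_\lambda$. Let $u_k=\lambda^k\varepsilon$ and $s_k=u_1+\dots+u_k$, and set
$$w_k=E_{\hat e(\varepsilon)}\big[(u_k\vee N(\tilde Z_{s_k}))^\theta;\ \tilde\tau>s_k\big],\qquad w_0=\varepsilon^\theta.$$

During a time $u_k$, the process $\tilde Z$ started from $y$ lies below $\hat Z$ started from $y+(u_k,0)$. As long as $u_{k-1}\le c_\lambda$, we have $s_k\le1$ and $u_k\le u_{k-1}^{1/\alpha}$. The latter gives
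$$N(y+(u_k,0))\le2^\alpha\,(u_{k-1}\vee N(y)).$$
So (7.3) yields $w_k\le C_1w_{k-1}$, with $C_1$ independent of $\lambda$. Therefore
$$P_{\hat e(\varepsilon)}(\tilde\tau>1)\le u_k^{-\theta}w_k\le(C_1\lambda^{-\theta})^k.$$
Choose $\lambda$ with $\lambda^\eta\ge C_1$, and take the first $k$ with $u_k>c_\lambda$. ∎

### Upper bound and discreteness

Let $I=[x,x+\varepsilon]$ with $\varepsilon\le1$, and let $\omega$ be the oscillation of $F'$ on $I$. Suppose $I$ meets $\mathcal C$. The slope of a supporting line at a contact point lies between the one-sided derivatives of $F$ there. So (7.1) gives, for all $s\ge0$,
$$X^+_{x+\varepsilon}(s)+\tfrac{s^2}2\ge-\omega\varepsilon-\omega s,\qquad X^-_x(s)+\tfrac{s^2}2\ge-\omega\varepsilon-\omega s.$$

The objects $\omega$, $X^+_{x+\varepsilon}$ and $X^-_x$ are independent. Put $\zeta=2(\varepsilon+\omega^\alpha)$, so that $(\omega,\omega\varepsilon)<\hat e(\zeta)$. Applying Lemma 10 on both sides gives
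$$P(I\cap\mathcal C\ne\emptyset)\le C\,E\min(1,\zeta^{2\theta-2\eta}).$$
By scaling and (3.4), $P(\zeta>v)\le C\varepsilon/v$. Consequently,
$$P(I\cap\mathcal C\ne\emptyset)\le\begin{cases}C\varepsilon^{2\theta-2\eta}&\text{if }2\theta-2\eta<1,\\ C\varepsilon&\text{if }2\theta-2\eta>1.\end{cases}$$

If $2\theta\le1$, covering by dyadic intervals and letting $\eta\to0$ gives $\dim_H\mathcal C\le1-2\theta$.

The condition $2\theta>1$ is equivalent to $\rho<1/(\alpha+2)$. In this case, the expected number of dyadic intervals of generation $n$ that meet $\mathcal C$ in a given bounded set is bounded in $n$. By Fatou's lemma, $\mathcal C$ is locally finite.

### Lower bound

Assume $2\theta<1$. Let $B_\varepsilon(x)$ be the event that, for both signs,
$$\varepsilon^{1+1/\alpha}+\varepsilon^{1/\alpha}s+X^\pm_x(s)>0\quad(0\le s\le1),\qquad X^\pm_x(s)+s^2/2\ge0\quad(s\ge1).$$

The second condition has positive probability. Indeed, $\inf_{u\ge0}(L_u+u)>-\infty$ by the law of large numbers, and by Lemma 5(b) the pair $(L_1,\int_0^1L)$ can be arbitrarily large. So Harris's inequality and (7.2) give
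$$P(B_\varepsilon(x))\ge c\,\varepsilon^{2\theta}\qquad(\varepsilon\le1).$$

Let $0\le x<y\le1$ and $d=y-x$. On $B_\varepsilon(x)\cap B_\varepsilon(y)$, the first condition holds for $X_x^-$ and $X_y^+$ up to time $1$, and for $X_x^+$ and $X_y^-$ up to time $d/2$. These four events involve increments over disjoint intervals. Hence, by (7.2),
$$P(B_\varepsilon(x)\cap B_\varepsilon(y))\le C\varepsilon^{4\theta}d^{-2\theta}.$$

Fix $0<\gamma<1-2\theta$, and consider the random measures $\pi_\varepsilon(dx)=\varepsilon^{-2\theta}1_{B_\varepsilon(x)}\,dx$ on $[0,1]$. Their masses have means bounded below and second moments bounded above. Their energies
$$\iint|x-y|^{-\gamma}\,\pi_\varepsilon(dx)\,\pi_\varepsilon(dy)$$
have bounded means.

By the Paley–Zygmund and Markov inequalities, there are $c,C>0$ such that, for each $\varepsilon$, with probability at least $c$ the mass is at least $c$ and the energy is at most $C$. With probability at least $c$, this happens along a random sequence $\varepsilon_n\to0$. A weak limit point $\pi$ along that sequence is nonzero and has finite $\gamma$-energy.

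Each point $x$ in the support of $\pi$ is a limit of points $x_n$ for which $B_{\varepsilon_n}(x_n)$ occurs. By (7.1),
$$F(y)\ge F(x_n)+F'(x_n)(y-x_n)-2\varepsilon_n^{1/\alpha}\qquad(y\in\mathbb R).$$
The slopes $F'(x_n)$ are bounded, so passing to a subsequence gives a supporting line at $x$. Thus $\pi$ is carried by $\mathcal C$. By Frostman's criterion, $\dim_H\mathcal C\ge\gamma$ with positive probability.

Adding an affine function to $F$ does not change $\mathcal C$. So translating the increments of $L$ only translates $\mathcal C$, and $\dim_H\mathcal C$ is almost surely constant by ergodicity. Letting $\gamma\uparrow1-2\theta$ completes the proof. ∎
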